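\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\diff}{\mathrm{d}}
\newcommand{\Tan}{\mathrm{T}}
\newcommand{\Hom}{\mathrm{H}}
\newcommand{\cu}{c_{\mathrm{u}}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}

\title{Homoclinic orbits in subcritical Tonelli Lagrangian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a $C^\infty$ connecting theorem for Tonelli Lagrangian systems on closed manifolds of any dimension, at energies below the Ma\~n\'e critical value of the universal cover. A hyperbolic periodic orbit acquires a transverse homoclinic after an arbitrarily $C^\infty$-small perturbation, except possibly when it has positive action, torsion homology class, and mean index one or two. On surfaces, we apply this to the minimal boundaries of Asselle, Benedetti, and Mazzucchelli, and deduce that positive topological entropy is $C^\infty$-generic on subcritical energy levels. Finally, we show that a $C^\infty$-generic convex hypersurface in $\R^{2n}$, $n\geq2$, has positive topological entropy, and that all its hyperbolic closed characteristics have transverse homoclinics.
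\end{abstract}

\maketitle

\section{Introduction}

A problem going back to Poincar\'e asks whether a hyperbolic periodic orbit of a Hamiltonian system, on a compact energy level, can be given a transverse homoclinic by a small perturbation. If the perturbation of the flow is only required to be $C^1$-small, the answer is positive, by the work of Takens \cite{Tak} and Xia \cite{Xia}. In the $C^\infty$ topology, the general results that we know rely on low dimensional topology. They are due to Pixton \cite{Pix}, Oliveira \cite{Oli}, and Le Calvez and Sambarino \cite{LS} for surface maps, and to Colin, Dehornoy, Hryniewicz, and Rechtman \cite{CDHR} for Reeb flows in dimension three.

The situation is similar for the weaker question of whether positive topological entropy is generic. It is $C^\infty$-generic for positively curved 2-spheres \cite{KW} and for three-dimensional Reeb flows \cite{CDHR}, while Contreras' theorem for geodesic flows in higher dimension \cite{Con10} holds in the $C^2$ topology of metrics. Even on surfaces, the subcritical levels of exact magnetic flows escape these results, as they are not of contact type \cite{CMP}. For magnetic flows on surfaces, Miranda \cite{Mir} obtained positive entropy by a $C^\infty$-small perturbation when there is a non-hyperbolic periodic orbit, and by a $C^1$-small one when there are infinitely many periodic orbits.

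In this paper we answer Poincar\'e's question in the $C^\infty$ topology and in every dimension for subcritical Tonelli levels, apart from one explicit class of orbits. We deduce that positive entropy is $C^\infty$-generic on the subcritical levels of surfaces, and on convex hypersurfaces of any dimension.

\subsection{The setting}
Let $M$ be a closed connected manifold of dimension at least two, and $L:\Tan M\to\R$ a Tonelli Lagrangian, that is, a smooth function that is fiberwise superlinear and has $\partial^2_{vv}L>0$. Its Euler-Lagrange flow preserves the energy $E=\partial_vL\cdot v-L$. We identify an orbit $\gamma$ with its lift $(\gamma,\dot\gamma)$, and we call \emph{trace} its image in $M$. The periodic orbits with energy $e$ are the critical points of the free-period action
\[
\SSS_e(\gamma)=\int_0^T\big(L(\gamma,\dot\gamma)+e\big)\,\diff t,\qquad \gamma:\R/T\Z\to M,\quad T>0,
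\]
and the local minimizers of $\SSS_e$ are called \textbf{waists}. We set $e_0(L):=\max E(\cdot,0)$, and we denote by $\cu(L)$ the infimum of those $e$ such that $\SSS_e\geq0$ on smooth contractible closed curves. One has $e_0(L)\leq\cu(L)$. The energies $e<\cu(L)$ will be called \textbf{subcritical}. They include those of a particle confined in a potential well.

A non-constant periodic orbit $\gamma$ with energy $e$ is hyperbolic if its linearized Poincar\'e map in $E^{-1}(e)$ has no eigenvalue of modulus one. Unless we say otherwise, it is taken with its minimal period. A homoclinic of $\gamma$ is a different orbit that converges to $\gamma$ in both time directions. It is transverse if the stable and unstable manifolds of $\gamma$ meet transversely along it, within $E^{-1}(e)$. A transverse homoclinic survives small perturbations, and gives a horseshoe \cite{Sma}. Hence it gives positive topological entropy, and exponentially many periodic orbits with energy $e$.

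We write $\ind(\gamma^j)$ for the Morse index of $\SSS_e$ at the $j$-th iterate of $\gamma$. The \textbf{mean index} $\iota(\gamma):=\lim_j\ind(\gamma^j)/j$ of a hyperbolic orbit is a non-negative integer (Lemma~\ref{l:index}). We say that $\gamma$ is \textbf{exceptional} when all of the following hold:
\[
\SSS_e(\gamma)>0,\qquad \iota(\gamma)\in\{1,2\},\qquad [\gamma]\in\Hom_1(M;\Z)\text{ is a torsion class}.
\]

\subsection{Results in arbitrary dimension}
We say that a smooth function $W:\Tan M\to[0,\infty)$ \textbf{isolates} $\gamma$ when:
\begin{itemize}
\item $W$ is the sum of a function on $M$ and a compactly supported function;
\item the 2-jet of $W$ vanishes along $\gamma$;
\item $\gamma$ is the only orbit of $L$ with energy $e$ contained in $W^{-1}(0)$.
\end{itemize}
Such functions always exist, since every closed set is the zero set of a non-negative smooth function that is flat along it. One can take for $W$ a potential whenever no other orbit with energy $e$ moves within the trace of $\gamma$.

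\begin{thm}[Connecting theorem]\label{t:main}
Let $\gamma$ be a non-exceptional hyperbolic periodic orbit of $L$ with energy $e$ and action $\SSS_e(\gamma)\neq0$, and let $W$ isolate $\gamma$. Let $s_0>0$ be such that $L+s_0W$ is Tonelli and $e<\cu(L+s_0W)$. Then, for almost every $s\in(0,s_0)$, the orbit $\gamma$ has a homoclinic for the Lagrangian $L+sW$.
\end{thm}

If $e<\cu(L)$, every small $s_0$ is allowed. To state the generic version, fix a Tonelli Lagrangian $L_0$, an energy $e<\cu(L_0)$, and a closed disk bundle $\Omega\subset\Tan M$ whose interior contains the sublevel set $\{E\leq e\}$ of $L_0$. Let $\mathcal T$ be the space of Tonelli Lagrangians $L$ that agree with $L_0$ outside $\Omega$ and satisfy $e<\cu(L)$, with the $C^\infty$ topology.

\begin{cor}\label{c:generic}
For all $L$ in a residual subset of $\mathcal T$, every non-exceptional hyperbolic periodic orbit with energy $e$ has a transverse homoclinic.
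\end{cor}

We do not know whether the conclusion holds for exceptional orbits. Their iterates can cancel one another in homology, and then our argument gives nothing.

\subsection{Results on surfaces and on convex hypersurfaces}
Asselle, Benedetti, and Mazzucchelli \cite{ABM}, following Taimanov and \cite{CMP}, minimized the action over the boundaries of open subsets of a surface. These minimal boundaries contain a simple waist of negative action for every $e\in(e_0(L),\cu(L))$. Such an orbit is never exceptional, and this removes all assumptions from our theorem.

\begin{thm}\label{t:surfaces}
Let $M$ be a closed surface, $L$ a Tonelli Lagrangian, and $e\in(e_0(L),\cu(L))$. There exist an arbitrarily $C^\infty$-small 1-form $\theta$ and an arbitrarily $C^\infty$-small function $U$ on $M$ such that $L+\theta+U$ has a hyperbolic periodic orbit with energy $e$ and with a transverse homoclinic.
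\end{thm}

For a magnetic Lagrangian and a fixed energy, adding a small potential amounts to a conformal change of the metric, up to a time change. Thus, among the pairs of a metric and an exact magnetic field for which $e>0$ is subcritical, a $C^\infty$-open and dense subset has positive entropy at energy $e$.

Exceptional orbits are also absent from convex hypersurfaces. Here, a convex hypersurface is the smooth, positively curved boundary of a convex body.

\begin{thm}\label{t:convex}
Consider the space of convex hypersurfaces in $\R^{2n}$, $n\geq2$, with the $C^\infty$ topology.
\begin{itemize}
\item[(i)] On a residual subset, every hyperbolic closed characteristic has a transverse homoclinic.
\item[(ii)] On an open and dense subset, the characteristic flow has a horseshoe, and thus positive topological entropy.
\end{itemize}
\end{thm}

\subsection{The method}
In \cite{ABM}, as in the earlier works \cite{Ban,AMMP}, the high iterates of a waist are the starting points of minimax problems whose solutions are new periodic orbits. We run such a minimax from the iterate $\gamma^m$ of any hyperbolic orbit. By inserting closed curves of negative action, we keep the minimax value within a bounded distance of $\SSS_e(\gamma^m)$, uniformly in $m$. Along the family $L+sW$ the action of $\gamma^m$ is constant, while the minimax value is monotone, and its derivative controls the time that the new orbit spends far from $\gamma$. For almost every $s$ this time is bounded along a sequence $m\to\infty$, and a homoclinic appears in the limit.

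Several ingredients are borrowed. Inserting loops one at a time is Bangert's technique \cite{Ban}, used below the critical value in \cite{Con06,AMP,AMMP}. The resulting estimate is an analogue of a bound on Usher's boundary depth \cite{Ush}. Differentiating a minimax value is Struwe's argument \cite{Str}, and the use of a non-negative perturbation is in the spirit of Irie's closing lemma \cite{Iri}.

We know two earlier lines of work that are close to ours. Ginzburg and G\"urel \cite{GG}, and \c{C}ineli, Ginzburg, and G\"urel \cite{CGG}, combined the iterates of a hyperbolic orbit with bounds on action gaps in order to find infinitely many periodic orbits. Bernard \cite{Ber} found homoclinics to hyperbolic periodic orbits on a dense set of energy levels, for a class of systems with a saddle-center. For recent existence results for periodic orbits on subcritical levels in higher dimension, see \cite{ABMa,DMS}.

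\subsection{Organization of the paper}
Section~\ref{s:main} contains the proof of Theorem~\ref{t:main}. In Section~\ref{s:transverse} we make homoclinics transverse and deduce Corollary~\ref{c:generic}. Theorems~\ref{t:surfaces} and~\ref{t:convex} are proved in Sections~\ref{s:surfaces} and~\ref{s:convex}. The Appendix contains a local perturbation lemma needed for Theorem~\ref{t:convex}(ii).

\section{The connecting theorem}\label{s:main}

\subsection{Iterates of a periodic orbit}\label{s:forms}
We denote by $X_L$ the Euler-Lagrange vector field.

\begin{lem}\label{l:tangent}
Let $(J,\dot J)$ be a solution of the linearized flow along an orbit $q$, tangent to the energy level. If $J$ is parallel to $\dot q$ on an interval where $\dot q\neq0$, then $(J,\dot J)$ is a constant multiple of $X_L$.
\end{lem}

\begin{proof}
If $J=b(t)\dot q$, then $(J,\dot J)=bX_L+\dot b\,(0,\dot q)$ in coordinates. Applying $\diff E$ we obtain $\dot b\,\partial^2_{vv}L[\dot q,\dot q]=0$, so that $b$ is constant.
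\end{proof}

Let $\gamma$ be a non-constant orbit with period $p$ and energy $e$. Consider the functional
\[
\int \big(L(q,\dot q/u)+e\big)u\,\diff t
\]
of a curve $q$ and a positive function $u$. Its second variation at $(q,u)=(\gamma,1)$, in the direction $(\xi,\sigma)$, is the integral of a $p$-periodic quadratic expression in $(\xi,\dot\xi,\sigma)$. For $z\in S^1\subset\mathbb C$, integration over $[0,p]$ defines a Hermitian form $Q_z$ on the complex pairs such that $(\xi,\sigma)(t+p)=z\,(\xi,\sigma)(t)$.

Since the functional is invariant under reparametrization, the pairs $(\varphi\dot\gamma,\dot\varphi)$ belong to the kernel of $Q_z$. Modulo such pairs, we can make $\sigma$ constant if $z=1$, and zero if $z\neq1$. Thus $Q_1$ reduces to the Hessian of $\SSS_e$, whereas for $z\neq1$ the form $Q_z$ reduces to Bott's form \cite{Bot} of the fixed-period problem.

\begin{lem}\label{l:index}
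If $\gamma$ is hyperbolic, then $\iota=\iota(\gamma)$ is an integer, $\ind(\gamma)\leq\iota$, and
\[
\ind(\gamma^j)=\ind(\gamma)+(j-1)\,\iota,\qquad\forall j\geq1.
\]
In particular, if $\iota=0$ then all the iterates have index zero.
\end{lem}

\begin{proof}
Fourier decomposition gives $\ind(\gamma^j)=\sum_{z^j=1}\ind Q_z$. For $z\neq1$, the kernel of Bott's form consists of the Floquet solutions with multiplier $z$, and so it is trivial. Hence $\ind Q_z$ is constant on the connected set $S^1\setminus\{1\}$, and its value is $\iota$. After multiplication by $\exp(\mathrm i\vartheta t/p)$ with $\vartheta$ small, a finite dimensional subspace on which $Q_1$ is negative becomes one on which $Q_{\exp(\mathrm i\vartheta)}$ is negative. Therefore $\ind Q_1\leq\iota$.
\end{proof}

\subsection{The functional setting}
For the rest of this section we work under the assumptions of Theorem~\ref{t:main}. We denote by $p$ the period of $\gamma$, and we set
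\[
A:=\SSS_e(\gamma)\neq0,\qquad k_j:=\ind(\gamma^j),\qquad L_s:=L+sW,\quad s\in[0,s_0].
\]
Let $E_s$ be the energy of $L_s$. For every $s$, the curve $\gamma$ is a hyperbolic orbit of $L_s$ with the same energy, action, and Hessians as for $L$.

We fix a smooth contractible closed curve $\beta$ and a number $\tau\in(0,1/s_0)$ such that
\begin{equation}\label{e:negative}
\mathcal A(\beta)<0,\qquad\text{where}\quad \mathcal A(\zeta):=\int\big(L_{s_0}(\zeta,\dot\zeta)+e+s_0\tau\big)\,\diff t.
\end{equation}
We may modify $L$ outside a large disk bundle in order to make it quadratic at infinity \cite[Prop.~18]{CIPP}. Since the energy increases along the rays of the fibers, this affects neither the sets $\{E_s\leq e+1\}$, nor the flows on them, nor~\eqref{e:negative}.

For a given integer $m\geq1$, let $X$ be the connected component of $W^{1,2}(\R/\Z,M)\times(0,\infty)$ containing $\gamma^m$. A pair $(x,T)$ stands for the curve $\zeta(t)=x(t/T)$. We use the standard metric on the first factor and $\diff T^2/T^2$ on the second, so that $X$ is complete. Fix a smooth convex function $\phi:\R\to[0,\infty)$ that vanishes precisely on $(-\infty,0]$ and satisfies $\phi'\leq1$. We define
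\[
P(T):=\frac\tau m\,\phi(T-2mp),\qquad
R(\zeta):=\int_0^TW(\zeta,\dot\zeta)\,\diff t+P(T),\qquad
F_s:=\SSS_e+sR.
\]
The functional $F_s$ has a locally Lipschitz gradient. Its critical points are the periodic orbits of $L_s$ with energy
\begin{equation}\label{e:energy}
e+sP'(T)\in[e,e+s_0\tau/m].
\end{equation}
We write $X_s^c:=\{F_s<c\}$. Since $R\geq0$, these sets shrink as $s$ increases.

\begin{lem}\label{l:PS}
For every $K>0$, the norm of $\diff R$ is bounded on $\{R\leq K\}$. Moreover, every Palais-Smale sequence of $F_s$ contained in $\{R\leq K\}$, at a level $c\neq0$, has a convergent subsequence.
\end{lem}

\begin{proof}
The period is bounded on $\{R\leq K\}$, and $\|\diff R\|\leq\mathrm{const}\cdot(1+T)$ since $W$ is a potential outside a compact set. This proves the first claim.

Suppose that $T\to0$ along a Palais-Smale sequence. The derivative of $F_s$ with respect to $\log T$ is then $\int_0^T(e-E_s)\,\diff t$, and tends to zero. As $L_s$ is quadratic at infinity, we infer that $\int_0^T|\dot\zeta|^2\diff t\to0$, and so $c=0$. We may thus assume that the periods converge to some $T_*>0$. The sequence is then a Palais-Smale sequence for the free-period action of $L_s$ at energy $e+sP'(T_*)$. Such sequences are precompact when the periods stay in a compact subset of $(0,\infty)$, see \cite[Lemma~5.3]{Abb}.
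\end{proof}

Let $C_j$ be the circle of the time shifts of $\gamma^j$. All homology groups below have coefficients in $\Z_2$.

\begin{lem}\label{l:local}
Let $j<2m$ be such that $C_j\subset X$, and set $c:=jA$. For every $s\in[0,s_0]$ and $\epsilon>0$, the circle $C_j$ has an open neighborhood $\NN\subset X_s^{c+\epsilon}$ such that
\[
\Hom_d(X_s^c\cup\NN,X_s^c)\cong
\begin{cases}\Z_2,& d\in\{k_j,k_j+1\},\\ 0,&\text{otherwise.}\end{cases}
\]
The group in degree $k_j+1$ is generated by a closed $k_j$-disk bundle $D_j$ over $C_j$, independent of $s$, such that $F_s<c$ on $D_j\setminus C_j$.
\end{lem}

\begin{proof}
The function $P$ vanishes near $C_j$. The Hessian of $F_s$ along $C_j$ does not depend on $s$, and by hyperbolicity its kernel is $\Tan C_j$. We take for $D_j$ the exponential of a small disk bundle in the negative eigenbundle. It consists of smooth curves, and so one radius works for all $s\in[0,s_0]$. The statement is now the usual consequence of the Morse-Bott lemma and of the Thom isomorphism. Although $F_s$ need not be $C^2$, the Morse-Bott lemma applies after the standard retraction onto a finite dimensional manifold of broken orbits, which preserves index, nullity, and local homology; see \cite{AM} for the free-period setting.
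\end{proof}

\subsection{Inserting curves of negative action}
The next lemma is the only place where we use that $e$ is subcritical.

\begin{lem}\label{l:insert}
There exists $B>0$, independent of $m$, and a homotopy $h_t:X\to X$, $t\in[0,1]$, such that $h_0=\mathrm{id}$ and
\[
F_s\circ h_t\leq F_s+B,\qquad F_s\circ h_1\leq F_s-1,\qquad\forall s\in[0,s_0],\ t\in[0,1].
\]
\end{lem}

\begin{proof}
We choose closed balls $M_1,\dots,M_I\subset M$ and continuous functions $\chi_i:M\to[0,1]$, supported in the interior of $M_i$, such that $\max_i\chi_i\equiv1$. For $q\in M_i$, we choose a smooth path from $q$ to $\beta(0)$ that depends smoothly on $q$.

Given an integer $N\geq1$, we build loops $\lambda_i(q,t)$ based at $q\in M_i$, for $t\in[0,1]$. The loop $\lambda_i(q,0)$ is trivial and has period zero. As $t$ increases, the loop first follows a growing part of the chosen path and comes back. Once its tip has reached $\beta(0)$, we create $N$ copies of $\beta$ at the tip, one after the other. Each copy is created by inserting a constant arc of growing duration, and then deforming it into $\beta$ through a fixed smooth based homotopy.

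Completed copies of $\beta$ have negative action. Hence there is $B_0>0$, independent of $N$, such that
\[
\mathcal A(\lambda_i(q,t))\leq B_0,\qquad \mathcal A(\lambda_i(q,1))\leq B_0+N\mathcal A(\beta).
\]
Let $\lambda(q,t)$ be the concatenation of the loops $\lambda_i(q,t\chi_i(q))$, $i=1,\dots,I$, where the $i$-th factor is trivial if $q\notin M_i$. With $B:=IB_0$, we have $\mathcal A(\lambda(q,t))\leq B$. We also have $\mathcal A(\lambda(q,1))\leq B+N\mathcal A(\beta)\leq-1$ if $N$ is large.

We define $h_t(\zeta)$ to be the concatenation of $\zeta$ and $\lambda(\zeta(0),t)$, the periods being added. The inserted loops are piecewise smooth and uniformly Lipschitz, and $h$ is continuous. Since $W\geq0$ and $P'\leq\tau$, we have $F_s(h_t(\zeta))\leq F_s(\zeta)+\mathcal A(\lambda(\zeta(0),t))$.
\end{proof}

\subsection{The minimax values}
From now on we assume that $m|A|>B+1$, and we set
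\[
a:=mA,\qquad k:=k_m,\qquad D:=D_m.
\]
The interval $[a-B-1,a+B+1]$ does not contain $0$, and it contains $jA$ only if $j<2m$. We view $D$ as a $(k+1)$-chain, and we define
\begin{align*}
c^+(s)&:=\inf\big\{c>a\ \big|\ [D]=0\text{ in }\Hom_{k+1}(X_s^c,X_s^a)\big\},\\
c^-(s)&:=\inf\big\{c\leq a\ \big|\ [\partial D]\in\operatorname{im}\big(\Hom_k(X_s^c)\to\Hom_k(X_s^a)\big)\big\}.
\end{align*}
Both functions are non-decreasing in $s$, since the sublevel sets shrink. Moreover $-\infty\leq c^-(s)<a\leq c^+(s)\leq\infty$. If $k=0$, then $\partial D$ is empty and $c^-\equiv-\infty$.

\begin{lem}\label{l:alternative}
For each $s$, either $c^+(s)\leq a+B$ or $c^-(s)\geq a-B-1$.
\end{lem}

\begin{proof}
Suppose that $c^-(s)<a-B-1$. There is a chain $Z$ in $X_s^a$ such that $Y:=\partial(D+Z)$ lies in $X_s^{a-B-1}$. The homotopy of Lemma~\ref{l:insert} keeps $D+Z$ in $\{F_s\leq a+B\}$, keeps $Y$ in $X_s^a$, and finally brings $D+Z$ into $X_s^a$. Therefore $[D]=[D+Z]=0$ in $\Hom_{k+1}(X_s^c,X_s^a)$ for all $c>a+B$.
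\end{proof}

We record both values in the non-decreasing function
\[
g_m(s):=\min\{c^+(s),a+B+1\}+\max\{c^-(s),a-B-2\}.
\]
Its total variation on $[0,s_0]$ is at most $2B+3$, regardless of $m$.

\begin{prop}\label{p:critical}
Assume that $g_m$ is differentiable at $s\in(0,s_0)$, with $g_m'(s)<K$. Then $F_s$ has a critical point $\zeta$ that is not an iterate of $\gamma$ and satisfies
\[
|F_s(\zeta)-mA|\leq B+1,\qquad R(\zeta)\leq K+1.
\]
\end{prop}

\begin{proof}
By Lemma~\ref{l:alternative}, one of the values $c^\pm(s)$ lies in $[a-B-1,a+B]$. We call it $c$. Both summands of $g_m$ are monotone, and so the corresponding function satisfies
\begin{equation}\label{e:slope}
c^\pm(s+\delta)<c+K\delta\qquad\text{for all small }\delta>0.
\end{equation}
Suppose by contradiction that every critical point of $F_s$ at level $c$ with $R\leq K+1$ is an iterate of $\gamma$. If some $C_j\subset X$ has $jA=c$, then $j$ is unique, and we let $\NN$ be given by Lemma~\ref{l:local}. When $c<a$ we choose $\NN\subset X_s^a$. If there is no such $j$, we set $C_j:=\NN:=\varnothing$.

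Let $\eta_t$ be the flow of $-\nabla F_s/(1+\|\nabla F_s\|^2)^{1/2}$. We claim that, for every small $\delta>0$, there is $t>0$ such that
\begin{equation}\label{e:push}
\eta_t\big(X_{s+\delta}^{c+K\delta}\big)\subset X_s^c\cup\NN.
\end{equation}
Choose $\rho>0$ such that $\NN$ contains the $2\rho$-neighborhood of $C_j$. By Lemma~\ref{l:PS}, there is $\kappa>0$ such that $F_s$ decreases along the flow at a rate at least $\kappa$ at all the points where
\[
|F_s-c|\leq\kappa,\qquad R\leq K+1,\qquad \operatorname{dist}(\cdot,C_j)\geq\rho.
\]
Set $t:=K\delta/\kappa$, and let $x\in X_{s+\delta}^{c+K\delta}$ satisfy $F_s(\eta_t(x))\geq c$. Up to time $t$, the trajectory of $x$ stays in $\{c\leq F_s<c+K\delta\}$. Moreover,
\[
\delta R(x)=F_{s+\delta}(x)-F_s(x)<K\delta.
\]
If $\delta$ is small, then $K\delta<\kappa$ and $t<\rho$, and the bound on $\diff R$ keeps $R$ below $K+1$ up to time $t$. The value of $F_s$ drops by less than $\kappa t$, and so the trajectory must come $\rho$-close to $C_j$. Its speed is at most one, and therefore it ends in $\NN$. This proves~\eqref{e:push}. We now distinguish two cases.

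\smallskip
\emph{Case $c=c^+(s)$.} By~\eqref{e:slope}, there is a chain in $X_{s+\delta}^{c+K\delta}$ whose boundary is $D$ modulo a chain in $X_s^a$. The flow fixes $C_m$ and preserves $X_s^a$. Hence~\eqref{e:push} implies that
\[
[D]=0\quad\text{in }\Hom_{k+1}(X_s^c\cup\NN,X_s^a).
\]
If $c=a$, this contradicts Lemma~\ref{l:local}. If $c>a$, the class $[D]$ is non-zero in $\Hom_{k+1}(X_s^c,X_s^a)$. Otherwise, by the compactness of chains, it would already vanish at a level smaller than $c$. The exact sequence of the triple then gives $\Hom_{k+2}(X_s^c\cup\NN,X_s^c)\neq0$. Thus $C_j$ is non-empty and $k+2\in\{k_j,k_j+1\}$. By Lemma~\ref{l:index},
\[
(j-m)\,\iota\in\{1,2\},\qquad (j-m)A>0.
\]

\emph{Case $c=c^-(s)$.} Here $k\geq1$, and so $\iota\geq1$ by Lemma~\ref{l:index}. By~\eqref{e:slope}, the cycle $\partial D$ is homologous within $X_s^a$ to a cycle in $X_{s+\delta}^{c+K\delta}$. By~\eqref{e:push}, the class $[\partial D]$ comes from $\Hom_k(X_s^c\cup\NN)$. It does not come from $\Hom_k(X_s^c)$, again by the compactness of chains. Hence $\Hom_k(X_s^c\cup\NN,X_s^c)\neq0$. Thus $C_j$ is non-empty and $k\in\{k_j,k_j+1\}$. Since $j\neq m$ and $\iota\geq1$,
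\[
(m-j)\,\iota=1,\qquad (m-j)A>0.
\]

In both cases $\iota\in\{1,2\}$ and $A>0$. Moreover, the distinct iterates $\gamma^j$ and $\gamma^m$ are freely homotopic, so that $[\gamma]$ is a torsion class. Therefore $\gamma$ is exceptional, contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
For all large $m$ we have $g_m'\geq0$ almost everywhere and $\int_0^{s_0}g_m'\,\diff s\leq2B+3$. By Fatou's lemma, $\liminf_mg_m'(s)<\infty$ for almost every $s$. Fix such an $s$. There are $K>0$ and infinitely many $m$ to which Proposition~\ref{p:critical} applies.

For these $m$ we obtain periodic orbits $\zeta_m$ of $L_s$, with periods $T_m$, that are not iterates of $\gamma$. Their energies tend to $e$ by~\eqref{e:energy}, and
\begin{equation}\label{e:bounds}
\SSS_e(\zeta_m)=mA+O(1),\qquad \int_0^{T_m}W(\zeta_m,\dot\zeta_m)\,\diff t\leq K+1.
\end{equation}
The velocities are uniformly bounded and $A\neq0$, so that $T_m\to\infty$.

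Let $d_m$ be the largest distance in $\Tan M$ from a point of $\zeta_m$ to $\gamma$. We claim that $d_m$ stays away from zero. Otherwise, along a subsequence, the invariant probability measures on $\zeta_m$ converge to the one on $\gamma$. Then $\SSS_e(\zeta_m)/T_m\to A/p$, and~\eqref{e:bounds} gives $T_m/m\to p$. For large $m$ we thus have $P'(T_m)=0$, and $\zeta_m$ has energy exactly $e$. This is impossible, since a hyperbolic periodic orbit has a neighborhood in its energy level that contains no other entire orbit.

Choose a point of $\zeta_m$ at distance $d_m$ from $\gamma$. A subsequence of these points converges to some $y\in E_s^{-1}(e)\setminus\gamma$. Let $y(t)$ be its orbit for $L_s$. Since $T_m\to\infty$, the estimate~\eqref{e:bounds} yields
\[
\int_{-\infty}^\infty W(y(t))\,\diff t\leq K+1.
\]
The integrand is uniformly continuous and non-negative, and so it tends to zero as $t\to\pm\infty$. The $\alpha$-limit and the $\omega$-limit of $y$ are thus non-empty invariant subsets of $W^{-1}(0)$. On the latter set $\diff W=0$, so they consist of orbits of $L$ with energy $e$. Since $W$ isolates $\gamma$, both limit sets are equal to $\gamma$, and $y$ is a homoclinic.
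\end{proof}

\section{Transverse homoclinics}\label{s:transverse}

\begin{lem}\label{l:transverse}
Let $y=(q,\dot q)$ be a homoclinic of a hyperbolic periodic orbit $\gamma$ with energy $e$. There is a smooth function $V$, supported in an arbitrarily small neighborhood of a point of $y$, such that $y$ is a transverse homoclinic of $\gamma$ for $L+\epsilon V$ whenever $\epsilon\neq0$ is small. If $e>e_0(L)$ and $q$ leaves the trace of $\gamma$, one can take instead for $V$ a potential.
\end{lem}

\begin{proof}
Choose a short embedded arc of $q$ on which $\dot q\neq0$. Let $\rho\geq0$ be a function on $M$ that vanishes on the arc and has positive definite Hessian transversally to it. We set $V:=\chi\rho$. Here $\chi\geq0$ is a bump function on $\Tan M$ around an interior point of the lifted arc, whose support misses $\gamma$ and the rest of $y$.

In the situation of the last sentence of the lemma, $q$ is an immersion. Every point of its trace outside the trace of $\gamma$ has finitely many preimages. Choose such a point with the least number $N$ of preimages. Nearby, the trace of $q$ is the union of $N$ embedded arcs, and each of its points has at least $N$ preimages. Hence the $N$ arcs coincide near the chosen point, and we can take for $\chi$ a bump function on $M$.

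In either case $V$ vanishes near $\gamma$, and its 1-jet vanishes along $y$. Thus $y$ is still a homoclinic with energy $e$. We pass to the dual Hamiltonians, whose derivative at $\epsilon=0$ is $-V$ up to the Legendre transform. Fix a point of $y$ after its last passage through the support of $V$. At that point, the tangent space $\Lambda^{\mathrm s}$ of the stable manifold does not depend on $\epsilon$, while the tangent spaces $\Lambda^{\mathrm u}_\epsilon$ of the unstable manifold form a smooth path. All these spaces are Lagrangian and contain $X_L$. By variation of constants, the crossing form of this path on $\Lambda^{\mathrm u}_0\cap\Lambda^{\mathrm s}$ is, up to an overall sign,
\[
\xi\longmapsto\int\chi(y(t))\;\diff^2\rho(q(t))\big[J_\xi(t),J_\xi(t)\big]\,\diff t,
\]
where $(J_\xi,\dot J_\xi)$ is the linearized solution through $\xi$. By Lemma~\ref{l:tangent}, this form is definite modulo $X_L$. A crossing with non-degenerate crossing form is isolated \cite{RS}. We apply this fact in the symplectic reduction by $X_L$, and obtain $\Lambda^{\mathrm u}_\epsilon\cap\Lambda^{\mathrm s}=\R X_L$ for all small $\epsilon\neq0$.
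\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:generic}]
The space $\mathcal T$ is open in a separable affine Fr\'echet space. Hyperbolic orbits have locally unique continuations. By the Lindel\"of property, there are countably many open sets $\mathcal U_i\subset\mathcal T$, and continuous families $\gamma_i(L)$, $L\in\mathcal U_i$, that include all the hyperbolic periodic orbits with energy $e$. Let $\mathcal V_i\subset\mathcal U_i$ be the set where $\gamma_i(L)$ is exceptional or has a transverse homoclinic. It is open, since the mean index is locally constant.

Let us show that $\mathcal V_i$ is dense in $\mathcal U_i$. Adding to $L$ a small function that is constant near the energy level has the effect of shifting the energy. The derivative of the action of the continued orbit with respect to the energy is its period. We may thus assume that $\SSS_e(\gamma_i(L))\neq0$. If $\gamma_i(L)$ is not exceptional, we apply Theorem~\ref{t:main} with $W$ supported in $\Omega$ and $s$ small, and then Lemma~\ref{l:transverse}.

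The required residual set is the intersection of the open and dense sets $\mathcal V_i\cup(\mathcal T\setminus\overline{\mathcal U_i})$.
\end{proof}

\section{The case of surfaces}\label{s:surfaces}

Let $M$ be a closed surface and $e\in(e_0(L),\cu(L))$. If $M$ is oriented, $\SSS_e$ has a minimizer on the space of oriented boundaries of open subsets of $M$. This minimal boundary has negative action, and its components are simple waists \cite[Theorem~1.1 and Lemma~2.6]{ABM}. If $M$ is not orientable, a minimal boundary of the orientation double cover projects to a collection of waists with embedded traces and negative total action \cite[Theorem~3.2]{ABM}. In both cases, some component is a waist $\beta$ with negative action and trivial normal bundle, which covers an embedded periodic orbit $\gamma$.

\begin{lem}\label{l:hyperbolic}
Let $\rho\geq0$ be a function on $M$ that vanishes on the trace of $\gamma$ and has positive Hessian transversally to it. For every $\epsilon>0$, $\gamma$ is a hyperbolic orbit of $L+\epsilon\rho$.
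\end{lem}

\begin{proof}
Let $p$ be the period of $\beta$, and $Q_z$ its forms from Section~\ref{s:forms}. Since $\beta$ is a waist, $Q_1\geq0$. Let $\nu$ be a periodic vector field transverse to $\beta$. Modulo reparametrizations, we can assume that $\xi=w\nu$ for a complex function $w$. The integrand of $Q_z$ is strictly convex in $\sigma$, and its pointwise minimum over $\sigma$ has the form
\[
b_1|\dot w|^2+2b_2\operatorname{Re}(\dot w\overline w)+b_3|w|^2,
\]
with real periodic coefficients and $b_1>0$. This expression does not increase if we replace $w$ by the periodic function $|w|$. Hence $Q_z\geq0$ for all $z\in S^1$.

The forms associated with $L+\epsilon\rho$ are $Q_z+\epsilon\int_0^p\diff^2\rho[\xi,\overline\xi]\,\diff t$. Suppose that the new Poincar\'e map of $\beta$ has an eigenvalue $z\in S^1$. There is a complex linearized solution $(J,\dot J)$, tangent to the energy level and not a multiple of the vector field, such that $J(t+p)=zJ(t)+b\dot\beta(t)$ for some constant $b$. Choose a function $\varphi$ with $\varphi(t+p)=z\varphi(t)+b$. The pair $(J-\varphi\dot\beta,-\dot\varphi)$ lies in the kernel of the new form. Since $Q_z\geq0$, the field $J$ is everywhere parallel to $\dot\beta$. This contradicts Lemma~\ref{l:tangent}.
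\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:surfaces}]
By Lemma~\ref{l:hyperbolic}, after adding a small potential we can assume that $\gamma$ is hyperbolic. Its action is still negative.

Since $e>e_0(L)$, at each point of the trace of $\gamma$ there are exactly two tangent velocities with energy $e$, one in each direction. Hence the only other possible orbit with energy $e$ in this trace is the curve $\overline\gamma$ that runs along it backwards. Suppose that $\overline\gamma$ is an orbit. Choose a 1-form $\alpha$ with $\alpha(\dot\gamma)\equiv1$, and a function $f$ that vanishes on the trace of $\gamma$ and has $\diff f\neq0$ at some point of it. We add to $L$ a small non-zero multiple of
\[
G(q,v):=f(q)\big(\alpha_q(v)-1\big),
\]
which is the sum of a 1-form and a potential. The 1-jet of $G$ vanishes along $\gamma$, so $\gamma$ remains a hyperbolic orbit with the same energy and action. The energy function does not change over the trace. Along $\overline\gamma$ we have $\partial_vG=0$ and $\partial_qG=(\alpha(v)-1)\diff f\not\equiv0$. Thus $\overline\gamma$ is no longer an orbit.

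Now let $W\geq0$ be a potential that vanishes precisely on the trace of $\gamma$, and to infinite order. It isolates $\gamma$, and $e$ is still subcritical because our perturbations are small. As $\gamma$ has negative action, Theorem~\ref{t:main} provides a homoclinic after adding $sW$, for arbitrarily small $s$. This homoclinic leaves the trace of $\gamma$, since $W$ isolates $\gamma$. By Lemma~\ref{l:transverse}, one more small potential makes it transverse.
\end{proof}

\section{Applications to convex hypersurfaces}\label{s:convex}

\begin{proof}[Proof of Theorem~\ref{t:convex}]
Let $\Sigma\subset\R^{2n}=\Tan^*\R^n$ be a convex hypersurface. We write it as a regular level $H_0^{-1}(e)$ of a smooth function with positive definite Hessian and quadratic growth. Let $\chi:\R^n\to[0,1]$ be a compactly supported smooth function equal to $1$ near the projection of $\{H_0\leq e\}$. The function
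\[
H(q,p):=\chi(q)H_0(q,p)+(1-\chi(q))\big(|p|^2+e+1\big)
\]
defines a Tonelli Hamiltonian on the cotangent bundle of a large torus, with $H^{-1}(e)=\Sigma$. Let $L$ be the dual Lagrangian. Some fibers miss $\{H\leq e\}$, and so $e<e_0(L)\leq\cu(L)$. A $C^\infty$-small compactly supported perturbation of $L$ produces a $C^\infty$-small perturbation of $\Sigma$.

Let $\gamma$ be a hyperbolic closed characteristic of $\Sigma$. Its action $\SSS_e(\gamma)=\int_\gamma p\,\diff q$ is positive, because $\Sigma$ is star-shaped with respect to an interior point. By the Morse index theorem \cite{Dui,Lon}, $\iota(\gamma)$ is the mean Conley-Zehnder index of the linearized flow along $\gamma$. On a convex hypersurface with $n\geq2$, this mean index is strictly larger than $2$, see \cite[Section~I.7]{Eke} and \cite[Chapter~15]{Lon}. Hence $\gamma$ is not exceptional. By Theorem~\ref{t:main} and Lemma~\ref{l:transverse}, it has a transverse homoclinic on hypersurfaces arbitrarily $C^\infty$-close to $\Sigma$.

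Statement (i) now follows from the countability argument in the proof of Corollary~\ref{c:generic}. As for (ii), the existence of a transverse homoclinic is an open condition, and we only need to prove its density. Every convex hypersurface has a closed characteristic \cite{Wei}. By Lemma~\ref{l:create}, after a $C^\infty$-small perturbation it has a hyperbolic one, and the previous paragraph applies.
\end{proof}

\appendix

\section{Creating hyperbolic periodic orbits}

The following lemma is in the tradition of the Birkhoff-Lewis theorem, and related statements appear in \cite{Con10}. We include a proof for completeness.

\begin{lem}\label{l:create}
If a compact hypersurface $\Sigma\subset\R^{2n}$ has a closed characteristic, then there are hypersurfaces arbitrarily $C^\infty$-close to $\Sigma$ with a hyperbolic closed characteristic.
\end{lem}

\begin{proof}
We fix $r$ and look for a smooth $C^r$-small perturbation. Let $\Psi$ be the Poincar\'e map of the closed characteristic, with fixed point $0$. By writing the hypersurface as a graph in a symplectic flow box, we can realize any small Hamiltonian perturbation of $\Psi$ supported near $0$.

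We first arrange that $\Lambda:=\diff\Psi(0)$ has simple eigenvalues, and that the rotation angles of its elliptic planes are rationally independent together with $2\pi$. If $\Lambda$ is hyperbolic we are done. Otherwise, we split the section symplectically as $\{(u,w)\}$, where $u$ is the elliptic component and $w$ the hyperbolic one.

By the normal form theorem for symplectic maps \cite{MHO}, for every $N$ there are symplectic coordinates in which $\Psi$ has the same $N$-jet at $0$ as $\Lambda\circ\psi$. Here $\psi$ is the time-one map of a $\Lambda$-invariant polynomial Hamiltonian with no terms of degree less than three. We take $N$ large and cut off the remainder, by means of a generating function, in a small ball. After this $C^r$-small perturbation, $\Psi=\Lambda\circ\psi$ near $0$.

An invariant polynomial has no terms linear in $w$, and its restriction to $\{w=0\}$ depends only on the actions $I$ of the elliptic planes. Thus $\Psi$ preserves $\{w=0\}$, and acts there by
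\[
(\vartheta,I)\mapsto(\vartheta+\nabla h(I),I).
\]
By a further small perturbation, we can assume that $\diff^2h(0)$ is invertible. Arbitrarily close to $0$ there is then a periodic point $x\in\{w=0\}$ with all the actions positive. Let $\ell$ be its minimal period.

The differential $\diff\Psi^\ell(x)$ preserves the $u$-space and the $w$-space. On the latter it is a product of matrices close to the hyperbolic block of $\Lambda$, and so it is hyperbolic by the cone criterion. On the former it is the shear $(\vartheta,I)\mapsto(\vartheta+SI,I)$, where $S=\ell\,\diff^2h$ is symmetric and invertible. We compose $\Psi$ with a small Hamiltonian diffeomorphism, supported near $x$ and fixing $x$, whose differential there is
\[
(\vartheta,I,w)\mapsto(\vartheta,I+\epsilon S^{-1}\vartheta,w),\qquad\epsilon>0.
\]
The eigenvalues on the $u$-space become the roots of $\lambda^2-(2+\epsilon)\lambda+1$, which are not on the unit circle. Hence $x$ becomes a hyperbolic periodic point.
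\end{proof}

\end{document}
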